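\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Proof}{\noindent{\it Proof:}\ }
\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gout}{\mathfrak{g}_{\mathrm{out}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
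\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\Nil}{\mathcal{N}ilp}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{\bf On the Frobenius pull-back of bundles and conformal blocks at fractional level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simple, simply connected group with dual Coxeter number $h$. We show that the Frobenius pull-back of $G$-bundles on a curve of characteristic $p$ lifts to characteristic zero as a twisted $\cD$-module: the direct image of the structure sheaf is the reduction modulo $p$ of the sheaf of coinvariants of the simple affine vertex algebra of level $-h+h/p$. The conformal blocks at this level therefore have rank equal to the degree of the generalized Verschiebung. The $\cD$-module is simple, and its characteristic cycle specializes to the limit at $t=0$ of the stack of $t$-connections with zero $p$-curvature.
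\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq 2$ in characteristic $p>0$, and let $\Bun(X)$ be the stack of bundles on $X$ under a simple, simply connected group $G$. For vector bundles, Laszlo and Pauly \cite{LP} extended the $p$-curvature and the Hitchin morphism to $t$-connections, and so deformed the global nilpotent cone over the affine line. The smallest piece of their family is the locus where the $p$-curvature vanishes. At $t=1$ it is the stack $Y$ of \emph{dormant} connections, which is $\Bun(X^{(p)})$ by Cartier descent. Forgetting the connection gives the Frobenius pull-back, or generalized Verschiebung,
$$\Ver:\ Y=\Bun(X^{(p)})\longrightarrow\Bun(X).$$
As $t$ tends to $0$, the stack $Y$ degenerates to a cycle $\Lambda$ on the global nilpotent cone, in which the zero section has multiplicity $\deg\Ver$. For $G=SL_2$ and a general curve, this degree was computed by Lange--Pauly and Osserman in genus two \cite{LaP} \cite{Oss}, and by Kondo--Wakabayashi and Zhang in every genus \cite{KoW} \cite{Zh}.

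\bigskip\noindent
The purpose of this note is to show that these objects come from characteristic zero, more precisely from conformal field theory at fractional level. Let $h$ be the dual Coxeter number of $G$. Assume that $p$ is very good for $G$ and prime to $h$; for $SL_r$ this only says that $p\nmid r$. Let $L_\kappa$ be the simple affine vertex algebra of level
$$\kappa=-h+\frac hp ,$$
a boundary admissible level in the sense of Kac and Wakimoto \cite{KW89} \cite{KW17}. On a curve of characteristic zero, the coinvariants of $L_\kappa$ form a twisted $\cD$-module $\cC$ on the stack of $G$-bundles. The duals of its fibres are the spaces of conformal blocks. When the curve is a lift of $X$, we construct a flat model of $\cC$ with
$$\cC\otimes k\ =\ \Ver_*\,\cO_Y ,$$
where $k$ is the residue field (Theorem \ref{main}). This has the following consequences.
\begin{enumerate}
\item[(a)] For every complex curve of genus $g$ and every very stable $G$-bundle on it, the space of conformal blocks of $L_\kappa$ has dimension $\deg\Ver$. For instance, for $\mathfrak{sl}_2$ at level $-4/3$ the dimension is $2^{g-1}+3^{g-1}+6^{g-1}$.
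\item[(b)] On a curve with good reduction at $p$, the $\cD$-module $\cC$ is simple.
\item[(c)] On such a curve, the characteristic cycle of $\cC$ specializes to $\Lambda$.
\end{enumerate}
Thus the degeneration of \cite{LP} is the passage from a $\cD$-module of characteristic zero to its characteristic cycle. At the other admissible levels with denominator $p$, we prove that every non-zero subquotient of $\cC$ has rank $m\deg\Ver$ and characteristic cycle specializing to $m\Lambda$, for some integer $m\geq1$ (Theorem \ref{general}). We do not treat composite denominators.

\bigskip\noindent
In genus one, Arakawa, van Ekeren and Li \cite{AEL} proved that the conformal blocks at an admissible level form a holonomic system, whose rank is the number of admissible weights. We know of no published analogue of (a), (b) or (c) in higher genus. Formulas of Verlinde type have long been known to count dormant opers, through the work of Mochizuki \cite{Moc} and Wakabayashi's proof of Joshi's conjecture \cite{Wak}. Affine vertex algebras in characteristic $p$ are studied in \cite{AW} \cite{ATV} \cite{DL}, with a level lying in the ground field. Here the level is not $p$-integral, and this is what drives the proof. After the currents are multiplied by $p$, the vertex algebra becomes commutative modulo $p$: it is the ring of functions on connections on a disc. The Kac--Wakimoto character formula then shows that the singular vectors become the $p$-curvature. The device of rescaling a Lie algebra by $p$ to get a commutative reduction is familiar from $p$-adic representation theory \cite{ArW}.

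\section{Notations}

\subsection{}
We denote by $G$ a split, simple, simply connected group over $\Z_{(p)}$, by $\g$ its Lie algebra, by $\theta$ its highest root, by $e_\theta$ a Chevalley vector for $\theta$, and by $h$ the dual Coxeter number. The invariant form $(\ ,\ )$ is normalized by $(\theta,\theta)=2$. \emph{Throughout, $p$ is very good for $G$ and prime to $h$.} The form is then perfect over $\Z_{(p)}$, and $\g\otimes\overline\F_p$ is a simple $G$-module. Curves are smooth, projective and geometrically connected of genus $g\geq2$, unless stated otherwise.

\subsection{}\label{levels}
The admissible levels with denominator $p$ are the numbers
$$\kappa=-h+\frac{h+\ell}{p},\qquad \ell\in\Z_{\geq0},\quad p\nmid h+\ell .$$
We fix one of them. The \emph{boundary} level is the case $\ell=0$. We put $c=p\kappa$, which is a unit of $\Z_{(p)}$.

Let $V_\kappa$ be the vacuum module over $\Q$, with vacuum vector $\vac$, for the central extension of $\g_\Q((z))$ with cocycle $\kappa\Res(d\xi,\eta)$. Let $L_\kappa$ be its simple quotient. Both are graded by \emph{weight}, $\g z^{-n}$ having weight $n$. Their characters are power series in $q$ with coefficients in the representation ring of $G$. The character of $V_\kappa$ does not depend on $\kappa$, and we write it $\ch V$. The Kac--Wakimoto formula (\cite{KW89}; formula (5) of \cite{KW17}) compares $L_\kappa$ with the integrable module $L_\ell$:
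\begin{equation}\label{KW}
\frac{\ch L_\kappa}{\ch V}(q)=\frac{\ch L_\ell}{\ch V}(q^p)=1-\chi_{(\ell+1)\theta}\,q^{p(\ell+1)}+\text{higher terms}.
\end{equation}
Here $\chi_\lambda$ is the irreducible character of highest weight $\lambda$. For $\ell=0$ we have $\ch L_0=1$, so the graded dimension of $L_\kappa$ is
\begin{equation}\label{product}
\prod_{n\geq1,\ p\nmid n}(1-q^n)^{-\dim\g}.
\end{equation}

\subsection{}\label{charts}
Let $X$ be a curve over a field or a discrete valuation ring $R$, which is a $\Z_{(p)}$-algebra. The stack $\Bun(X)$ is smooth over $R$ with geometrically irreducible fibres. A \emph{chart} is a smooth morphism $S\to\Bun(X)$ with $S$ affine, of pure relative dimension $n$ over $R$. We denote by $P$ the corresponding bundle, and by $T_S$ and $T^*S$ the tangent sheaf and the cotangent bundle relative to $R$.

The Kodaira--Spencer map $T_S\to H^1(X_S,\ad P)$ is surjective. By Serre duality it embeds the $S$-scheme of Higgs fields in $T^*S$. Let $\Nil_S\subset T^*S$ be the closed cone of nilpotent Higgs fields. A bundle is \emph{very stable} if it has no non-zero nilpotent Higgs field. This is an open condition in any family of curves and bundles, since the projectivized cone is proper.

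\section{The stack of dormant connections}

\subsection{}
In characteristic zero the following lemma is due to Laumon, Faltings and Ginzburg \cite{Lau} \cite{Fal} \cite{Gin}. We recall the argument, which also works in very good characteristic.

\begin{lemma}\label{cone}
Over an algebraically closed field of characteristic $0$ or $p$, one has $\dim\Nil_S\leq n$. In particular the very stable bundles are dense.
\end{lemma}

\Proof There are finitely many nilpotent orbits in $\g$, and the orbit maps are separable. Each nilpotent element $e$ lies in the nilradical $\mathfrak u$ of the Lie algebra $\mathfrak q$ of a parabolic subgroup $Q$ containing the centralizer of $e$ (\cite{Jan}, sections 2 and 5).

Let $Z$ be a smooth dense open subset of a reduced component of $\Nil_S$. On a dense open subset of $X\times Z$ the Higgs field $\phi$ stays in one orbit. There it defines a reduction of $P$ to $Q$ for which $\phi$ has values in $\mathfrak u$. As $G/Q$ is proper, the reduction extends outside codimension two, hence to $X\times Z$ after shrinking $Z$. The Kodaira--Spencer class of a vector tangent to $Z$ then comes from $H^1(X,\mathfrak q_P)$, and it pairs to zero with $\phi$ because $(\mathfrak q,\mathfrak u)=0$. So the Liouville form vanishes on $Z$. Thus $Z$ is isotropic and $\dim Z\leq n$. Finally, an irreducible cone of dimension $\leq n$ which dominates a component of $S$ lies in the zero section.\cqfd

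Over a field, we write $[\mathcal F]$ for the $n$-dimensional cycle of a coherent sheaf $\mathcal F$ on $T^*S$ supported on $\Nil_S$. By the lemma it is additive in exact sequences.

\subsection{}\label{Lambda}
Let $X$ be defined over an algebraically closed field $k$ of characteristic $p$. The stack $\Conn$ of $G$-bundles with connection is affine over $\Bun(X)$. Let $Y\subset\Conn$ be the closed substack where the $p$-curvature vanishes. By Cartier's theorem (\cite{Kat}, Theorem 5.1), $Y=\Bun(X^{(p)})$. So $Y$ is smooth and irreducible, and its pull-back $Y_S$ to a chart is smooth of pure dimension $n$. We denote by $\deg\Ver$ the length of the fibre of $Y_S\to S$ over a generic point. It does not depend on the chart. For $SL_r$ it is the degree of the rational map between the coarse moduli spaces.

The ring $\cO(Y_S)$ is generated by the affine-linear functions of the connection, and so it is filtered by degree. Its Rees ring defines the closure of
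$$\{t\nabla\ :\ t\neq0,\ \nabla\in Y_S\}$$
in the scheme of $t$-connections of \cite{LP}. The fibre of this closure at $t=0$ is $\Spec\gr\cO(Y_S)\subset T^*S$. It is supported on $\Nil_S$, because the $p$-curvature of a $0$-connection $\phi$ is $\phi^{[p]}$.

\begin{definition}
The limit cycle $\Lambda$ is given on each chart by $\Lambda_S=[\gr\cO(Y_S)]$.
\end{definition}

Passing to the associated graded does not change the generic rank over $S$. Hence the zero section has multiplicity $\deg\Ver$ in $\Lambda$.

\subsection{}\label{disc}
Let $\cA$ be the $\F_p$-scheme of connections $d+A\,dz$ on the trivial bundle over the formal disc, with $A=\sum_{n\geq1}A_nz^{n-1}$. We give weight $n$ to the coordinates of $A_n$. The group $G[[z]]$ acts by $\gamma\cdot A=\gamma A\gamma^{-1}-\gamma'\gamma^{-1}$. Let $G^+$ be the kernel of $G[[z]]\to G$.

The $p$-curvature $\psi=\psi(z)\in\g[[z]]$ transforms by conjugation. In a faithful representation it is given by
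\begin{equation}\label{psi}
\psi=(\partial_z+A)^p=\partial_z^{p-1}A+\cdots+A^p .
\end{equation}
Every term after the first is a product of at least two derivatives of $A$, each of order $\leq p-2$. The last term is the only one with $p$ factors. Let $\cA_0\subset\cA$ be the subscheme $\psi=0$.

\begin{lemma}\label{gauge}
Let $B$ be an $\F_p$-algebra.

(i) Given $A\in\cA(B)$ and elements $a_n\in\g\otimes B$ for $p\nmid n$, there is $\gamma\in G^+(B)$ with $(\gamma\cdot A)_n=a_n$ for all $p\nmid n$.

(ii) The map $A\mapsto(A_n)_{p\nmid n}$ is an isomorphism from $\cA_0$ to $\prod_{p\nmid n}\g$, and $\cA_0(B)=G^+(B)\cdot0$.
\end{lemma}

\Proof An element $\gamma\equiv1+z^n\xi$ modulo $z^{n+1}$ leaves $A_1,\dots,A_{n-1}$ unchanged and adds $-n\xi$ to $A_n$. This gives (i) by successive approximation.

Let $A$ and $\tilde A$ be dormant, let $p\mid n$, and suppose that $A_m=\tilde A_m$ for $m<n$. By \eqref{psi} the coefficient of $z^{n-p}$ in the difference of their $p$-curvatures is $(p-1)!\,(A_n-\tilde A_n)$. Hence $A_n=\tilde A_n$. So the map in (ii) is injective on $B$-points. By (i) it is already surjective on $G^+(B)\cdot0$.\cqfd

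\section{The vacuum module modulo $p$}

\subsection{}
For $\xi\in\g((z))$, let $J(\xi)$ be $p$ times the operator by which $\xi$ acts on $V_\kappa$. For $\gamma\in G[[z]]$ we have
\begin{align}
[J(\xi),J(\eta)]&=p\,J([\xi,\eta])+pc\Res(d\xi,\eta),\label{comm}\\
\gamma J(\xi)\gamma^{-1}&=J(\Ad_\gamma\xi)+c\Res(\gamma^{-1}d\gamma,\xi).\label{conj}
\end{align}
Let $\cV\subset V_\kappa$ be the $\Z_{(p)}$-span of the vectors $J(\xi_1)\cdots J(\xi_j)\vac$. It is filtered by the number $j$ of factors. By \eqref{comm} it has a Poincar\'e--Birkhoff--Witt basis, and
$$\gr\cV=\Sym\big(\g((z))/\g[[z]]\big).$$
We view this ring, through the residue pairing, as the ring of functions of a formal Higgs field $\phi(z)dz$.

The lattice $\cV$ is stable under changes of the coordinate $z$, and under the group scheme $G[[z]]$ by \eqref{conj}. Let $T$ be the translation operator. Then $T\vac=0$ and
$$e^{wT}J(az^{-n})e^{-wT}=J\big(a(z-w)^{-n}\big)\qquad(a\in\g).$$
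So $\cV$ and its filtration are also stable under the operators $T^m/m!$.

By \eqref{comm} the operators $J(\xi)$ commute modulo $p$. Hence there is a graded isomorphism
\begin{equation}\label{classical}
\cV/p\cV\ \stackrel{\sim}{\longrightarrow}\ \cO(\cA),\qquad\vac\mapsto1,
\end{equation}
under which $J(\xi)$ becomes multiplication by $c\Res(\xi,A\,dz)$. By \eqref{conj} it is $G[[z]]$-equivariant. The operator $e^{wT}$ becomes the substitution $A(z)\mapsto A(z+w)$.

\subsection{}
Let $\cL$ be the image of $\cV$ in $L_\kappa$, and let $\cI$ be the kernel of $\cV\to\cL$. Both are free of finite rank in each weight. By the Sugawara construction, the maximal submodule of $V_\kappa$ is stable under $T$ and under coordinate changes. So $\cI$ is stable under all the operations above, and $I=\cI/p\cI$ is an ideal of $\cO(\cA)$ with quotient $\cL/p\cL$.

\begin{proposition}\label{local}
The subscheme $\Spec(\cL/p\cL)$ of $\cA$ contains $\cA_0$ and has the same underlying set. At the boundary level it is equal to $\cA_0$.
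\end{proposition}

\Proof The ideal $I$ is graded and is zero in weight $0$, so it vanishes at $A=0$. It is $G^+$-stable, so it vanishes on $\cA_0$ by Lemma \ref{gauge}(ii). We get a graded surjection $\cL/p\cL\to\cO(\cA_0)$. If $\ell=0$, both sides have graded dimension \eqref{product}, and the surjection is an isomorphism.

Now let $\ell$ be arbitrary. By \eqref{KW} the lowest weight in $\cI$ is $p(\ell+1)$, and in this weight there is a vector $s\notin p\cV$ on which the maximal torus acts through $(\ell+1)\theta$. It is killed by $z\g[[z]]$, which lowers the weight. So its reduction $\bar s$ is a non-zero $G^+$-invariant function on $\cA$. By Lemma \ref{gauge}(i), such a function is determined by its restriction to the slice
$$\Sigma=\{A\ :\ A_n=0\text{ for }p\nmid n\}.$$
A monomial of weight $p(\ell+1)$ on $\Sigma$ has at most $\ell+1$ factors. So the only one with torus character $(\ell+1)\theta$ is $(e_\theta,A_p)^{\ell+1}$. On the other hand $\psi(0)$ is $G^+$-invariant, and it equals $-A_p$ on $\Sigma$ by \eqref{psi}. After multiplying $s$ by a unit, we obtain
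\begin{equation}\label{singular}
\bar s=(e_\theta,\psi(0))^{\ell+1}.
\end{equation}
Apply $G(\overline\F_p)$ and $e^{wT}$. For each conjugate $e$ of $e_\theta$, the coefficients of the series $(e,\psi(w))^{\ell+1}$ lie in $I\otimes\overline\F_p$. These conjugates span $\g\otimes\overline\F_p$. So $\psi=0$ at every field-valued zero of $I$.\cqfd

In characteristic zero the next statement follows from Arakawa's theorem on associated varieties \cite{Ara}. We need it over $\Z_{(p)}$.

\begin{lemma}\label{symbols}
Let $\phi(z)$ be a zero of the ideal $\gr\cI\subset\gr\cV$ over a field of characteristic $0$ or $p$. Then $\phi(z)$ is nilpotent.
\end{lemma}

\Proof Put $j=p(\ell+1)$. The class in $\gr_j\cV$ of a vector of weight $j$ is a homogeneous polynomial $\sigma$ in $\phi(0)$ alone. The polynomials which come in this way from $\cI$ define a closed $G$-stable cone $Z\subset\g$ over $\Z_{(p)}$.

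By \eqref{psi} and \eqref{singular}, one of them reduces to a non-zero multiple of $(e_\theta,\phi(0)^{[p]})^{\ell+1}$. So every $a\in Z(\overline\F_p)$ satisfies $a^{[p]}=0$ and is nilpotent. Suppose that $Z(\overline\Q)$ contains a non-nilpotent element. Being closed and $G$-stable, it then contains a non-zero element of the split Cartan subalgebra. Rescale this element so that it is integral, with non-zero reduction, at a place above $p$. The reduction is a non-zero semisimple element of $Z(\overline\F_p)$, which is impossible. So both fibres of $Z$ consist of nilpotent elements.

Finally, applying $e^{wT}$ shows that the coefficients of each series $\sigma(\phi(w))$ lie in $\gr\cI$. Hence $\phi(w)$ is a point of $Z$.\cqfd

\section{The sheaf of coinvariants}

\subsection{}
Let $\cB$ be the stack over $\Z_{(p)}$ of triples $(X,x,P)$, consisting of a curve of genus $g$, a point on it and a $G$-bundle. Take a family of triples over an affine scheme $S$. Locally on $S$, choose a formal coordinate $z$ at $x$ and a trivialization of $P$ on the formal disc. Then
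$$\gout=H^0(X-x,\ad P)\subset\g\otimes\cO_S((z)).$$
Choose a connection on $P$ over the affine curve $X-x$, and write it $d+A^\circ dz$ on the punctured disc. For $\xi\in\gout$ put
$$J^\circ(\xi)=J(\xi)-c\Res(\xi,A^\circ dz).$$
By the residue theorem this does not depend on the connection. By \eqref{conj} it is compatible with changes of trivialization.

\begin{definition}
We denote by $\cC$ the quasi-coherent sheaf on $\cB$ given by
$$\cC_S=(\cL\otimes\cO_S)\big/J^\circ(\gout)(\cL\otimes\cO_S).$$
\end{definition}

Its formation commutes with arbitrary base change. In characteristic zero, $J^\circ/p$ is the canonical splitting of the central extension over $\gout$. So $\cC_\Q$ is the usual sheaf of coinvariants of $L_\kappa$ (\cite{FBZ}, chapter 18).

\begin{proposition}\label{reduction}
Let $(X,x)$ be a pointed curve over an algebraically closed field of characteristic $p$. On $\Bun(X)$, the sheaf $\cC$ is the direct image of the structure sheaf of a closed substack $Y^\ell\subset\Conn$ with $Y^\ell_{\mathrm{red}}=Y$. At the boundary level $Y^0=Y$, that is, $\cC=\Ver_*\cO_Y$.
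\end{proposition}

\Proof By \eqref{classical}, the operator $J^\circ(\xi)$ becomes multiplication by the function $c\Res(\xi,(A-A^\circ)dz)$ on $\cA\times S$. By Serre duality, these functions vanish at a point with values in an $S$-scheme if and only if $(A-A^\circ)dz$ extends to a section of $\ad P\otimes\omega_X$ over $X-x$. This means that $d+A\,dz$ extends to a connection on $P$ over $X$. So these functions cut out $\Conn_S$, and $\cC_S$ is the ring of
$$\Conn_S\cap\big(\Spec(\cL/p\cL)\times S\big).$$
The $p$-curvature of a connection on $X$ vanishes as soon as it vanishes on the formal disc. We conclude by Proposition \ref{local}.\cqfd

\subsection{}
We give $\cC_S$ the filtration induced by that of $\cV$. The operator $J^\circ(\xi)$ raises the filtration by one, and its symbol is multiplication by the class of $\xi$. Hence $\gr\cC_S$ is a quotient of
\begin{equation}\label{grC}
\Sym H^1(X,\ad P)\big/(\gr\cI).
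\end{equation}
By Lemma \ref{symbols}, the spectrum of \eqref{grC} consists of nilpotent Higgs fields. If $S$ is noetherian and all the bundles of the family are very stable, this spectrum is supported on the zero section. Then \eqref{grC} is finite over $\cO_S$. We have proved:

\begin{lemma}\label{coherent}
The sheaf $\cC$ is coherent on the very stable locus of $\cB$.
\end{lemma}

\subsection{}\label{operators}
Let $(X,x)$ be a pointed curve over $R$ as in \ref{charts}, with a formal coordinate at $x$. By \cite{DS}, the stack $\Bun(X)$ is covered by charts $S$ which have \'etale coordinates, and over which $P$ is trivial both on $X-x$ and on the formal disc. From now on we only use such charts. Let $\partial_1,\dots,\partial_n$ be the coordinate vector fields and let $\gamma\in G(\cO_S((z)))$ be the transition function. Then $\gout$ is spanned over $\cO_S$ by the elements $\Ad_\gamma\xi_0$ with $\xi_0\in\g\otimes\cO(X-x)$, and we may take $A^\circ dz=-d\gamma\,\gamma^{-1}$. Here $d$ is the differential in $z$. On $\cL\otimes\cO_S$ we put
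$$\nabla_i=p\,\partial_i-J(\mu_i),\qquad\mu_i=(\partial_i\gamma)\gamma^{-1}.$$

For $\xi=\Ad_\gamma\xi_0$ one has $\partial_i\xi=[\mu_i,\xi]$ and $\partial_i\Res(\xi,A^\circ dz)=-\Res(\xi,d\mu_i)$. With \eqref{comm} this gives $[\nabla_i,J^\circ(\xi)]=0$. So $\nabla_i$ acts on $\cC_S$. Since $\partial_i\mu_j-\partial_j\mu_i=[\mu_i,\mu_j]$, we also have
\begin{equation}\label{relations}
[\nabla_i,f]=p\,\partial_if\quad(f\in\cO_S),\qquad[\nabla_i,\nabla_j]=pc\Res(d\mu_i,\mu_j).
\end{equation}
Let $\cD_S$ be the algebra generated by $\cO_S$ and the $\nabla_i$ with these relations. It is noetherian, and $\gr\cD_S=\Sym T_S$. After inverting $p$, it is the usual ring of differential operators twisted by $\kappa$, with its usual action on the coinvariants. Modulo $p$ it is commutative.

The symbol of $\nabla_i$ on $\gr\cC_S$ is, up to sign, multiplication by the Kodaira--Spencer class of $\partial_i$. These classes generate $H^1(X,\ad P)$. From \eqref{grC} we get:

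\begin{lemma}\label{cyclic}
The $\cD_S$-module $\cC_S$ is generated by the vacuum. Its filtration is good, and $\gr\cC_S$ is supported on $\Nil_S$.
\end{lemma}

In characteristic $p$, the operator $\nabla_i$ acts on $\cC_S=\cO(Y^\ell_S)$ as multiplication by the affine-linear function $-c\Res(\mu_i,A\,dz)$. So $\cD_S\to\cO(Y_S^\ell)$ is a surjection of rings, the $\cD_S$-submodules of $\cC_S$ are its ideals, and the filtration is the filtration by degree used in \ref{Lambda}.

\subsection{}
We shall need to know that the coinvariants do not vanish in characteristic zero. The proof is the sewing construction of Tsuchiya, Ueno and Yamada (\cite{TUY}, section 6), with a group element inserted at each node.

\begin{proposition}\label{nonzero}
On the very stable locus of $\cB_\Q$, the sheaf $\cC$ is locally free of constant rank $b(g,\kappa)\geq1$.
\end{proposition}

\Proof The level is not critical. So the Sugawara construction makes $\cC$ a twisted $\cD$-module on all of $\cB_\Q$, the curve being allowed to vary \cite{BZF}. It is coherent on the very stable locus by Lemma \ref{coherent}, hence locally free there. Since $\cB_\C$ is smooth and irreducible, it remains to find a non-zero conformal block at its generic point.

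On $\mathbb P^1_\C$ take $x=\infty$ and $2g$ further points $y_i^\pm$, with local coordinates $u_i^\pm$. Take also elements $\gamma_1,\dots,\gamma_g$ of $G$. Let $B_0$ be a completed local ring of the variety of all $(y_i^\pm,\gamma_i)$, and put $B=B_0[[q_1,\dots,q_g]]$. Plumbing by $u_i^+u_i^-=q_i$ gives a stable pointed curve over $B$. Gluing trivial bundles by the $\gamma_i$ gives a $G$-bundle on it. The gluing is constant, so $d$ is a connection on this bundle and we may take $A^\circ=0$. This family is versal for pointed curves with a bundle, because $H^1(\mathbb P^1,\cO)=0$. Hence the generic point of $\Spec B$ maps to the generic point of $\cB_\C$.

An element $\xi$ of $\gout$ is a power series in the $q_i$, whose coefficients are $\g$-valued rational functions on $\mathbb P^1$ with poles at $x$ and the $y_i^\pm$. Near a node, dropping the index $i$, it has the form $\sum a_{mn}(u^+)^m(u^-)^n$. Its expansions at $y^+$ and $y^-$ are
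$$\sum a_{mn}\,q^n(u^+)^{m-n}\qquad\text{and}\qquad\sum\Ad_\gamma(a_{mn})\,q^m(u^-)^{n-m}.$$
The simple module $L_\kappa$ has a non-degenerate bilinear form for which $-az^{-j}$ is adjoint to $az^j$. Let $\epsilon_e\in L_\kappa\otimes L_\kappa$ be the dual tensor in weight $e$, and put $\epsilon=\sum_e q^e(1\otimes\gamma)\epsilon_e$. Then
\begin{equation}\label{sewing}
\big(q^n\,az^{m-n}\otimes1+q^m\,1\otimes\Ad_\gamma(a)z^{n-m}\big)\,\epsilon=0 .
\end{equation}
Let $\epsilon^{(i)}$ be this tensor for the $i$-th node. Let $\Phi$ be the genus zero correlation function of the vertex algebra $L_\kappa$ at the $2g+1$ points. It is a linear form on $L_\kappa^{\otimes(2g+1)}$. It is invariant under the rational currents with poles at these points, and it takes the value $1$ on the tensor product of the vacua. By \eqref{sewing}, the $B$-valued form
$$v\longmapsto\Phi\big(v\otimes\epsilon^{(1)}\otimes\cdots\otimes\epsilon^{(g)}\big)$$
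is invariant under $\gout$. Its value on $\vac$ is $1$ modulo the $q_i$, so it is not zero.\cqfd

\section{The lifting and its characteristic cycle}

\subsection{}
Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ of characteristic zero, and algebraically closed residue field $k$ of characteristic $p$. Let $X$ be a curve over $R$ and choose $x\in X(R)$. We view $\cC$ as a sheaf on $\Bun(X)$. The symbols $Y$, $\Ver$ and $\Lambda$ refer to the special fibre $X_k$.

Let $M$ be a finitely generated module over $\cD_S\otimes K$ or $\cD_S\otimes k$, with a good filtration such that $\gr M$ is supported on $\Nil_S$. Its \emph{characteristic cycle} is $\CC(M)=[\gr M]$. It is independent of the good filtration, and additive in exact sequences. We denote by $\spe$ the specialization of cycles from the generic to the special fibre. A cycle over $\overline K$ is specialized through a finite extension of $K$ over which it is defined.

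\begin{theorem}\label{main}
Let $\kappa=-h+h/p$.

(i) The sheaf $\cC$ is flat over $R$, and $\cC\otimes k=\Ver_*\cO_Y$.

(ii) On the very stable locus, $\cC$ is a vector bundle of rank $b(g,\kappa)=\deg\Ver$.

(iii) The twisted $\cD$-module $\cC_{\overline K}$ is simple, and $\spe\CC(\cC_{\overline K})=\Lambda$.
\end{theorem}

We deduce this from a statement valid at all the levels of \ref{levels}.

\begin{theorem}\label{general}
Let $\kappa$ be any admissible level with denominator $p$. Let $N$ be a non-zero subquotient of the twisted $\cD$-module $\cC_{\overline K}$ on $\Bun(X_{\overline K})$. Then $\deg\Ver\geq1$, and there is an integer $m\geq1$ such that
$$\spe\CC(N)=m\Lambda$$
and $N$ has generic rank $m\deg\Ver$. In particular $\deg\Ver$ divides $b(g,\kappa)$.
\end{theorem}

\subsection{}
We begin with two lemmas. For a module $F$ and a central element $a$, we write $F[a]$ for the kernel of $a$ on $F$.

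\begin{lemma}\label{special}
Let $M$ be a finitely generated $\cD_S$-module, flat over $R$, with a good filtration such that $\gr M$ is supported on $\Nil_S$. Then $\spe\CC(M_K)=\CC(M/\pi M)$.
\end{lemma}

\Proof The Rees module $\tilde M=\bigoplus_j M_jt^j$ has neither $\pi$-torsion nor $t$-torsion. Put $E=\tilde M/\pi\tilde M$, a finitely generated module over $(\Sym T_{S_k})[t]$. By the snake lemma,
$$E/tE=\gr M/\pi\gr M,\qquad E[t]\simeq(\gr M)[\pi].$$
Let $E_0\subset E$ be the submodule of elements killed by a power of $t$. Then $E/E_0$ is the Rees module of $M/\pi M$, and there is an exact sequence
$$0\to E_0/tE_0\to E/tE\to\gr(M/\pi M)\to0 .$$
In particular $E_0$ is supported on the special fibre of $\Nil_S$, which has dimension $\leq n$ by Lemma \ref{cone}. So $E_0$ has finite length at each point of dimension $n$, and $[E_0/tE_0]=[E_0[t]]=[E[t]]$. Therefore
$$\CC(M/\pi M)=[\gr M/\pi\gr M]-[(\gr M)[\pi]].$$
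Now $F\mapsto[F/\pi F]-[F[\pi]]$ is additive on coherent sheaves supported on $\Nil_S$. It agrees with $F\mapsto\spe[F_K]$ when $F$ is the structure sheaf of an integral subscheme, vertical or not. So the two agree for $F=\gr M$.\cqfd

\begin{lemma}\label{multiple}
Let $U\subset\Bun(X)$ be an open substack meeting the special fibre, and let $N$ be a subquotient of the $\cD$-module $\cC$ on $U_K$. There is an integer $m$ such that $\spe\CC(N)=m\Lambda$ over $U$, and $N$ has generic rank $m\deg\Ver$.
\end{lemma}

\Proof A subquotient is the kernel of a surjection between two quotients. By additivity we may assume that $N$ is a quotient of $\cC_K$. Let $\cQ$ be the image of $\cC$ in $N$. It is flat over $R$, and on each chart it satisfies the hypotheses of Lemma \ref{special}, by Lemma \ref{cyclic}.

By \ref{operators}, the quotient $\cQ/\pi\cQ$ of $\cC\otimes k$ is the structure sheaf of a closed substack $Z\subset Y^\ell|_U$. The reduced stack of $Y^\ell$ is $Y$, which is irreducible. Let $m$ be the multiplicity of $Z$ at the generic point of $Y$. On a chart, $\cO(Z_S)$ has a finite filtration whose quotients are the rings of integral subschemes of $Y_S$. Every component of $Y_S$ occurs $m$ times, because $Y_S\to Y$ is smooth. The other subschemes have dimension $<n$, and so do their associated graded rings. Hence $\CC(\cO(Z_S))=m\Lambda_S$, and Lemma \ref{special} gives the first assertion.

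For the second, compare the multiplicities of the zero section. In $m\Lambda$ the multiplicity is $m\deg\Ver$. In $\CC(N)$ it is the generic rank of $N$. Every other component of $\CC(N)$ lies over a closed subset of $S_K$ of dimension $<n$, so its specialization does not contain the zero section.\cqfd

\noindent{\it Proof of Theorem \ref{general}:}\ Apply Lemma \ref{multiple} to $\cC_K$ itself. It shows that $b(g,\kappa)$ is a multiple of $\deg\Ver$. By Proposition \ref{nonzero} we get $\deg\Ver\geq1$.

Now let $N$ be a non-zero subquotient over $\overline K$, and let $P$ be a $\overline K$-point of its support. The bundle $P$ is trivial on $X-x$, so it comes from a point of the affine Grassmannian, which is ind-proper. After a finite extension of $R$, it therefore extends to an $R$-point of $\Bun(X)$. Since $R$ is complete with algebraically closed residue field, this point lifts to an $R$-point of a chart $S$.

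Let $U$ be a quasi-compact open substack containing the image of $S$. After a further finite extension, $N|_U$ is defined over $K$. By Lemma \ref{multiple}, we have $\spe\CC(N)=m\Lambda$ over $U$, and the generic rank is $m\deg\Ver$. So $m$ does not depend on $U$, and the equality of cycles holds everywhere.

It remains to see that $m\geq1$. The characteristic variety of $N$ on $S_K$ contains the point $(P,0)$. It is involutive and contained in $\Nil_S$, so all its components have dimension $n$. The closure of a component through $(P,0)$ meets the special fibre, because this point is integral. Hence $\spe\CC(N)$ is a non-zero effective cycle, and $m\geq1$.\cqfd

\noindent{\it Proof of Theorem \ref{main}:}\ The equality $\cC\otimes k=\Ver_*\cO_Y$ is Proposition \ref{reduction}. Take $N=\cC_K$ and $U=\Bun(X)$ in the proof of Lemma \ref{multiple}. Then $\cQ$ is the quotient of $\cC$ by its $R$-torsion subsheaf $\mathcal T$. Moreover $\cQ/\pi\cQ=\cO_Z$, where $Z$ is a closed substack of $Y^0=Y$ of generic multiplicity $m$, and $b(g,\kappa)=m\deg\Ver$. By Proposition \ref{nonzero}, $m\geq1$. As $Y$ is reduced and irreducible, this forces $Z=Y$ and $m=1$. Thus
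$$b(g,\kappa)=\deg\Ver,\qquad\spe\CC(\cC_K)=\Lambda .$$

Since $\cQ$ is flat, $\mathcal T/\pi\mathcal T$ is the kernel of $\cO_Y\to\cO_Z$, which is zero. On a chart, $\mathcal T$ is a finitely generated $\cD_S$-module, so it is killed by a power of $\pi$. Hence $\mathcal T=0$. This proves (i).

On the very stable locus $\cC$ is coherent, by Lemma \ref{coherent}. There $Y_S\to S_k$ is a finite morphism between smooth schemes of the same dimension, so it is flat. Together with (i), this shows that $\cC$ is locally free along the special fibre. It is locally free on the generic fibre by Proposition \ref{nonzero}. This proves (ii).

Finally, by Theorem \ref{general} every non-zero subquotient of $\cC_{\overline K}$ has generic rank at least $\deg\Ver$. This is the rank of $\cC_{\overline K}$ itself, and it is positive. So $\cC_{\overline K}$ is simple.\cqfd

\subsection{}
Every curve over an algebraically closed field of characteristic $p$ lifts to the Witt vectors, and $b(g,\kappa)$ does not depend on the curve. So the numerical part of Theorem \ref{main} needs no hypothesis on the curve in either characteristic.

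\begin{corollary}
Let $\kappa=-h+h/p$. For every curve of genus $g$ in characteristic $p$, the morphism $\Ver$ is finite and flat of degree $b(g,\kappa)$ over the very stable locus. For every complex curve of genus $g$ and every very stable $G$-bundle on it, the space of conformal blocks of $L_\kappa$ has this same dimension.
\end{corollary}

For $SL_2$ the degree is given, on a general curve, by the formula of \cite{KoW} and \cite{Zh}. We obtain:

\begin{corollary}
Let $p$ be an odd prime. On any very stable bundle over any complex curve of genus $g\geq2$, the space of conformal blocks of $\mathfrak{sl}_2$ at level $-2+2/p$ has dimension
$$p^{g-1}+\Big(\frac p2\Big)^{g-1}\ \sum_{j=1}^{p-1}\Big(\sin\frac{\pi j}{2p}\Big)^{2-2g}.$$
\end{corollary}

For $g=2$ this is $(p^3+2p)/3$. For $g=1$ the expression equals $p$, the number of admissible weights, in agreement with \cite{AEL}.

\begin{remark}\rm
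Take $R$ finite over $W(\overline\F_p)$, so that $\overline K\simeq\C$. Then Theorems \ref{main} and \ref{general} apply to a given complex curve for all but finitely many $p$. For a given $p$, they apply to a very general complex curve. In these cases, at the boundary level, the projectively flat algebraic connection on the conformal blocks over the very stable locus is irreducible, and the $\cD$-module $\cC$ is the minimal extension of its restriction to that locus.
\end{remark}

\begin{remark}\rm
For $\ell>0$ we have not determined the integer $m=b(g,\kappa)/\deg\Ver$. Formulas \eqref{KW} and \eqref{singular} suggest that it is the Verlinde number of $G$ in genus $g$ at level $\ell$.
\end{remark}

\end{document}
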